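# Serre's congruence subgroup conjecture for quaternion algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the higher-rank case of Serre's congruence subgroup conjecture for the norm-one group of every quaternion algebra over every number field. We deduce it for several further families of anisotropic groups. In particular, Kammeyer's conditional examples of uniform and non-uniform lattices with commensurable profinite completions become unconditional.

## 1. Introduction

Let $k$ be a number field, $S$ a finite set of places containing the archimedean ones, and $O$ the ring of $S$-integers. Let $G$ be an absolutely almost simple, simply connected $k$-group. We assume throughout:

**(H)** $\sum_{v\in S}\operatorname{rank}_{k_v}G\ge 2$, and $G$ is isotropic at every finite place of $S$.

Let $\hat G$ be the completion of $G(k)$ with respect to the finite-index subgroups of $G(O)$, and let $\mathbb A_S$ be the adeles away from $S$. Strong approximation gives an exact sequence
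$$1\to C\to \hat G\xrightarrow{\ \pi\ } G(\mathbb A_S)\to 1 .$$
The profinite group $C$ is the *congruence kernel*. It is trivial exactly when every finite-index subgroup of $G(O)$ is a congruence subgroup. Serre [Se] conjectured in 1970 that $C$ is finite.

### Previous results

For $k$-isotropic groups the conjecture was proved by Raghunathan [Rag], following Bass–Milnor–Serre, Matsumoto, Serre and others. Kneser, Rapinchuk and Tomanov treated many anisotropic groups; see [PlR, Ch. 9] and [PR2]. Prasad and Rapinchuk [PR1] computed $C$ whenever it is central.

For $G=\mathrm{SL}_1(D)$ with $D$ a division algebra, the known results require $S$ to be *infinite* [PR3, RR]. The strongest is Rapinchuk's theorem of 2026 for sets of positive Dirichlet density [Ra]. That paper describes the conjecture as completely open even for quaternion algebras. Computational evidence is given in [C+].

### New results

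**Theorem A.** *Let $D$ be a quaternion division algebra over $k$ which splits at every finite place of $S$, and at two or more places of $S$. For $G=\mathrm{SL}_1(D)$, the congruence kernel is central and finite, of order dividing the number of roots of unity in $k$. It is trivial if $D$ splits at some non-complex place of $S$.*

Together with [Se], this settles the conjecture in type $A_1$ over number fields. By Margulis arithmeticity, it covers all irreducible lattices in products of two or more groups $\mathrm{SL}_2$ over local fields of characteristic zero. Examples are the cocompact irreducible lattices in $\mathrm{SL}_2(\mathbb R)\times \mathrm{SL}_2(\mathbb R)$ and $\mathrm{SL}_2(\mathbb Q_p)\times\mathrm{SL}_2(\mathbb Q_q)$.

**Theorem B.** *Let $G$ be anisotropic and satisfy (H). Then $C$ is central and finite in each of the following cases.*

1. *$G=\mathrm{SL}_1(D)$, where $D$ has even degree, $D\otimes k_v=M_{r_v}(\Delta_v)$ with $\Delta_v$ a division algebra, and $\sum_{v\in S}\lfloor r_v/2\rfloor\ge2$.*
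2. *$G=\mathrm{Spin}(h)$ for a skew-hermitian form $h$ in four variables over a quaternion division algebra, and $G$ is isotropic at two places of $S$.*
3. *$G=\mathrm{SU}(h)$ for a hermitian form $h$ in at least two variables over a division algebra with involution of the second kind, and $G$ is isotropic at two places of $S$.*

The inequality in (1) follows from (H) unless one $r_v$ equals $3$ and all others equal $1$. Case (3), and nothing else in this paper, uses the recent preprint [OA].

**Corollary C.** *The group $\mathrm{SO}^0(7,1)\times \mathrm{SO}^0(7,1)$ contains a uniform and a non-uniform irreducible lattice with commensurable profinite completions.*

Kammeyer [Ka] proved this assuming Serre's conjecture in type ${}^2D_4$. We do not prove the conjecture for all groups. For example, $\mathrm{SL}_1(D)$ in odd degree, triality forms and type $E_6$ are not treated.

### Idea of the proof

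Take a random $\gamma\in G(O)$, with reduced trace $t$. If $C$ is not central, the centralizer of $\gamma$ is abnormally small modulo many primes (§3). In higher rank, however, the field $k(\gamma)$ contains a second independent norm-one unit. This unit may be enormous, but by genus theory its quadratic residue symbols are those of a divisor of $t^2-4$. A sieve (§5) shows that for almost all $\gamma$, no such divisor has the residue symbols that §3 requires.

Proving centrality through centralizers goes back to Serre and Prasad–Rapinchuk, and §2 adapts arguments from [PR3, §2]. Sieving in an arithmetic group by means of a spectral gap follows Bourgain–Gamburd–Sarnak.

**Notation.** A *prime* is a nonzero prime ideal of $O$, and $N\mathfrak a=|O/\mathfrak a|$. The set of primes splitting completely in $E$ is $\mathrm{Spl}(E)$. For $x\in\hat G$, we write $x_{\mathfrak q}$ for the $\mathfrak q$-component of $\pi(x)$. Commutator subgroups are understood to be closed.

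## 2. Simple quotients of the congruence kernel

Let $\mathcal A$ be the finite set of primes at which $G$ is anisotropic. Put
$$C_0=[C,\hat G],\qquad \hat G^+=\pi^{-1}\big(G(\mathbb A_{S\cup\mathcal A})\big).$$
We use four known results.

**(MP)** Every noncentral normal subgroup of $G(k)$ is the preimage of an open normal subgroup of $\prod_{\mathfrak q\in\mathcal A}G(k_{\mathfrak q})$. See [PR2, §3.5] for $\mathrm{SL}_1(D)$ and for non-triality forms of type $D_n$, and [OA] in general.

**(K1)** The group $C/C_0$ is finite, of order dividing the number of roots of unity in $k$. It is trivial if $S$ contains a finite place, or a real place where $G(k_v)$ is not simply connected [PR1; PR2, §§3.4–4.1].

**(K2)** Let $E/k$ be a finite Galois extension over which $G$ is an inner form. Let $S'$ be disjoint from $\mathcal A$ and consist of $S$ together with all of $\mathrm{Spl}(E)$ outside a set of Dirichlet density zero. Then the $S'$-congruence kernel is trivial ([RR] for $\mathrm{SL}_1(D)$; [Ra, Thm. 1.1] in general). Hence an extension of $G(\mathbb A_{S'})$ by a profinite group has trivial kernel if it splits over $G(k)$ with dense image [PR3, Prop. 2.1].

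**(K3)** For $\mathfrak q\notin\mathcal A$, the group $G(k_{\mathfrak q})$ has no proper noncentral normal subgroup, and its proper open subgroups are compact [PlR, §7.2; Pr].

By (K1), our task is to prove $C_0=1$. We will repeatedly use the three subgroups lemma in this form: $[[A,B],B]=1$ implies $[A,[B,B]]=1$. Note that $\pi$ is open and closed.

**Lemma 1.** *(a) A closed normal subgroup $N$ of $\hat G$ with $\pi(N)\supset\pi(\hat G^+)$ contains $\hat G^+$. (b) We have $[C_0,\hat G^+]=C_0$.*

*Proof.* (a) The group $\hat G/N$ is profinite. By (MP) and the density of $G(k)$, every open normal subgroup of finite index in $\hat G$ contains $\hat G^+$.

(b) By (a), $[\hat G^+,\hat G^+]=\hat G^+$. Work modulo $[C_0,\hat G^+]$. The three subgroups lemma gives $[C,\hat G^+]=1$. Let $B=\pi^{-1}(\prod_{\mathcal A}G(k_{\mathfrak q}))$. Since $[B,\hat G^+]\subset C$, the same lemma gives $[B,\hat G^+]=1$. So $C\subset\hat G^+$ commutes with $B\hat G^+=\hat G$. ∎

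For $\mathfrak q\notin\mathcal A$, let $\hat G_{\mathfrak q}$ be $C_0$ times the commutator subgroup of $\pi^{-1}(G(k_{\mathfrak q}))$. Since $C/C_0$ is central, this is the smallest closed subgroup containing $C_0$ and mapping onto $G(k_{\mathfrak q})$. It is normal in $\hat G$. The quotient $\hat G_{\mathfrak q}/C_0$ is topologically perfect and has no proper open subgroup of finite index. It follows that $[\hat G_{\mathfrak q},\hat G_{\mathfrak r}]\subset C_0$ for $\mathfrak q\ne\mathfrak r$. By Lemma 1(a), the $\hat G_{\mathfrak q}$ generate $\hat G^+$ topologically.

For a maximal proper open normal subgroup $M$ of $C_0$, put
$$W(M)=\{\mathfrak q\notin\mathcal A:\ \hat G_{\mathfrak q}\text{ does not normalize }M\}.$$

**Lemma 2.** *For every finite Galois extension $E/k$, the sum of $1/N\mathfrak q$ over $W(M)\cap\mathrm{Spl}(E)$ diverges.*

*Proof.* Suppose it converges. We may enlarge $E$ so that $G$ is inner over it. Put $T=\mathrm{Spl}(E)\setminus(W(M)\cup\mathcal A)$. Work modulo the intersection of the $\hat G$-conjugates $M'$ of $M$, and let $A$ be the image of $C_0$. Then $A$ is either elementary abelian or the direct product of the nonabelian simple groups $C_0/M'$.

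Let $\mathfrak q\in T$. The group $\hat G_{\mathfrak q}$ normalizes each $M'$ and has trivial image in $\mathrm{Out}(C_0/M')$. So it acts on $A$ by inner automorphisms. The centralizer $Z_{\mathfrak q}$ of $A$ in $\hat G_{\mathfrak q}$ therefore maps onto $G(k_{\mathfrak q})$, and so does $N_{\mathfrak q}=[Z_{\mathfrak q},Z_{\mathfrak q}]$. For $\mathfrak r\neq\mathfrak q$ we have $[\hat G_{\mathfrak r},Z_{\mathfrak q}]\subset A$, so $\hat G_{\mathfrak r}$ commutes with $N_{\mathfrak q}$.

Let $N$ be the closed normal subgroup generated by the $N_{\mathfrak q}$, $\mathfrak q\in T$. Applying (K2) with $S'=S\cup T$ to the quotient by $N$ gives $A\subset N$. Hence $A$ is abelian and commutes with $\hat G_{\mathfrak r}$ for $\mathfrak r\notin T$. It also commutes with $\hat G_{\mathfrak q}$ for $\mathfrak q\in T$, since that group acts by inner automorphisms. This contradicts Lemma 1(b). ∎

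## 3. A non-central kernel forces small centralizers

In §§3–6, $G$ is as in Theorem A. Fix a maximal $O$-order $\mathcal O$ in $D$. Let $\Gamma$ and $K_{\mathfrak q}$ be the norm-one groups of $\mathcal O$ and $\mathcal O_{\mathfrak q}$. For $\mathfrak q\notin\mathcal A$, identify $K_{\mathfrak q}$ with $\mathrm{SL}_2(O_{\mathfrak q})$. The profinite completion of $\Gamma$ is $\hat\Gamma=\pi^{-1}(\prod K_{\mathfrak q})$. Diameters of its finite quotients refer to a fixed finite generating set of $\Gamma$.

Suppose $C_0\ne1$. Fix $M$ as above, and put $F=C_0/M$ and $e=[C:C_0]$. Choose an open normal subgroup $V_1$ of $\hat\Gamma$ with $V_1\cap C\subset M$, and set $V=C_0V_1$. Then $V\cap C=C_0$, and $C_0\to F$ extends to a homomorphism $\rho:V\to F$ trivial on $V_1$.

Fix a finite set of primes $\Sigma$ and a compact set
$$\Omega=\pi^{-1}\Big(\prod_{\mathfrak r\in\Sigma}\Omega_{\mathfrak r}\times\prod_{\mathfrak r\notin\Sigma}K_{\mathfrak r}\Big),$$
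where each $\Omega_{\mathfrak r}\ni1$ is compact and $K_{\mathfrak r}$-bi-invariant. Call $x\in V$ **$\mathfrak q$-exceptional** if:

- the eigenvalues of $x_{\mathfrak q}$ modulo $\mathfrak q$ are distinct squares in $O/\mathfrak q$; and
- $x$ commutes with some $u\in\Omega$ such that the eigenvalues of $u_{\mathfrak q}$ modulo $\mathfrak q$ are non-squares.

**Proposition 3.** *Let $\mathfrak q\in W(M)$ have sufficiently large norm $q\equiv1\pmod 4$. There is an open normal subgroup $\hat\Delta$ of $\hat\Gamma$ such that:*

*(a) the proportion of cosets of $\hat\Delta$ containing a $\mathfrak q$-exceptional element is $O(q^{-2})$;*

*(b) both the diameter of $\hat\Gamma/\hat\Delta$ and the logarithm of its order are at most $\exp(O(\log^2q))$.*

*The constants are independent of $\mathfrak q$.*

*Proof.* **Step 1: labels.** Let $I=\hat G/V$, with base point $o$. The group $C_0$ acts trivially on $I$. Let $x\in\hat\Gamma$ and $i=go\in I$, and let $m$ be the length of the $x$-orbit of $i$. Define the *label*
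$$\ell(x,i)=\text{the conjugacy class in $F$ of }\rho(g^{-1}x^mg).$$
If $u$ commutes with $x$, then $\ell(x,ui)=\ell(x,i)$. Write $\rho_g(c)=\rho(g^{-1}cg)$. For $c\in C_0$ we have
$$\rho_g((xc)^m)=\rho_g(x^m)\,\rho_{x^{m-1}g}(c)\cdots\rho_{xg}(c)\,\rho_g(c).\tag{1}$$

**Step 2: test points.** Let $V_\Omega\subset V$ be the pointwise stabilizer of the finite set $\Omega o$. It is open and normal in $\hat\Gamma$, and $V_\Omega/C_0\cong\pi(V_\Omega)$. For large $q$ we have $\mathfrak q\notin\Sigma$ and $K_{\mathfrak q}\subset\pi(V_\Omega)$, and the residue characteristic $p$ does not divide $e|F|$.

Each pro-$p$ subgroup of $G(k_{\mathfrak q})$ has a unique pro-$p$ lift to $\hat G/C_0$. For subgroups of $K_{\mathfrak q}$, this lift lies in $V_\Omega/C_0$. Let $\tau(z)$ be the resulting lift of $\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. Let $\varpi$ be a uniformizer, and let $s$ be the $e$-th power of a lift of $\operatorname{diag}(\varpi,\varpi^{-1})$. If $g_{\mathfrak q}=\operatorname{diag}(\lambda,\lambda^{-1})$, then in $\hat G/C_0$
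$$gs=sg,\qquad g\tau(z)g^{-1}=\tau(\lambda^2z).\tag{2}$$

Put $J=\lceil3\log_2q\rceil$ and $Z=\varpi^{-1}O_{\mathfrak q}/O_{\mathfrak q}$. Our test points are
$$i(j,z,y)=s^j\tau(z)y\qquad(1\le j\le J,\ z\in Z,\ y\in\Omega o).$$
Let $I'$ be the union of their $\hat\Gamma$-orbits. With $h=2eJ+3$, put
$$V'=\{x\in V_\Omega: x_{\mathfrak q}\equiv1\bmod\varpi^h\}.$$

The normal subgroup $V'$ of $\hat\Gamma$ fixes every test point, and hence fixes $I'$ pointwise. Indeed, its elements with trivial $\mathfrak q$-component do so by (2). The pro-$p$ lift of the level-$\varpi^h$ subgroup does so because its conjugate by $s^j\tau(z)$ lies in the pro-$p$ lift of the level-$\varpi$ subgroup. Both $[\hat\Gamma:V']$ and $|I'|$ are $q^{O(J)}$.

Let $\hat\Delta$ be the intersection of the kernels of the surjections $\rho_g:V'\to F$, for $go\in I'$. It is normal in $\hat\Gamma$, and the labels of $x$ on $I'$ depend only on $x\hat\Delta$. As $F$ is simple, $V'/\hat\Delta\cong F^b$ with $b\le|I'|$.

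**Step 3: proof of (b).** Every generating set of $F^b$ has diameter $O_F(b^3)$. This is clear for abelian $F$. Otherwise we use the argument of Babai–Seress [BS]. For each $j\ne1$, words of bounded length can take any value in coordinate $1$ while being trivial in coordinate $j$. Form a balanced iterated commutator of depth $\lceil\log_2b\rceil$ whose entries include such a word for each $j\neq 1$. It has length $O(b^2)$ and is trivial outside coordinate $1$. Since $F$ is not solvable, it can be chosen nontrivial. Products of boundedly many of its conjugates by bounded words give the whole first factor. The same applies to each factor.

Schreier's lemma gives generators of $V'/\hat\Delta$ of length $O([\hat\Gamma:V'])$, and (b) follows.

**Step 4: exceptional elements have coinciding labels.** Fix a coset $x_0V'$ containing an exceptional element. After conjugating by $\hat\Gamma$, we may assume $(x_0)_{\mathfrak q}=\operatorname{diag}(\lambda,\lambda^{-1})$, where $\lambda$ is a square and $\lambda-\lambda^{-1}$ is a unit.

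Let $x\in x_0V'$ be exceptional, with witness $u$. Then $u_{\mathfrak q}$ is diagonal modulo $\varpi^h$. So $u\in u'V'$ with $u'_{\mathfrak q}=\operatorname{diag}(\mu,\mu^{-1})$ and $\mu$ a non-square. The point $y=uo$ is fixed by $x$, hence by $x_0$. By (2),
$$\ell\big(x,i(j,z,o)\big)=\ell\big(x,i(j,\mu^2z,y)\big)\quad\text{for all }j,z.\tag{3}$$
Since $-1$ is a square modulo $\mathfrak q$, the element $\mu^2$ is not a fourth power modulo $\mathfrak q$, whereas $\lambda^2$ is.

There are $O(q)$ choices of $(\mu\bmod\mathfrak q,\,y)$. For each choice, (3) defines a union of $\hat\Delta$-cosets. It thus suffices to prove the following: *for any $x\in x_0V'$ and Haar-random $c\in C_0$, the element $xc$ satisfies (3) with probability at most $2^{-J}$.* Note that $x$ acts on the points in (3) by $z\mapsto\lambda^2z$.

We need one observation. Let $\mathcal N\supset V$ be the normalizer of $M$ in $\hat G$. The group $\pi(\mathcal N)\cap G(k_{\mathfrak q})$ contains the maximal subgroup $K_{\mathfrak q}$, and it is proper because $\mathfrak q\in W(M)$. So it equals $K_{\mathfrak q}$. As $K_{\mathfrak q}$ is self-normalizing,
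$$g\in\mathcal N\ \Longrightarrow\ g_{\mathfrak q}\in K_{\mathfrak q}.\tag{4}$$

**Step 5: $F$ nonabelian.** Take $z=\varpi^{-1}$ in (3). This involves $2J$ orbits of $x$, and all their points have distinct images in $G(k_{\mathfrak q})/K_{\mathfrak q}$. By (4), the corresponding maps $\rho_g:C_0\to F$ have distinct kernels. Their values at $c$ are therefore independent and uniform. By (1), the $2J$ labels are the classes of independent uniform elements of $F$. Two such elements are conjugate with probability at most $1/2$, which gives the bound.

**Step 6: $F=\mathbb F_l$.** The group $\hat G/C_0$ acts smoothly on $\mathrm{Hom}_{\rm cont}(C_0,\overline{\mathbb F}_l)$. Put $v_{go}=\rho_g|_{C_0}$, so that $v_{gi}=gv_i$. By (1), $\ell(xc,i)-\ell(x,i)$ is the sum of $v_{i'}(c)$ over the $x$-orbit of $i$.

The vectors $v_o$ and $v_y$ are fixed by $\tau(O_{\mathfrak q})$. By (4), $v_o$ is not fixed by $\tau(\varpi^{-1})$. So $v_o$ has a nonzero component along some nontrivial character $\psi_0$ of $Z$. Let $\Psi$ be the orbit of $\psi_0$ under scaling by fourth powers, and put
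$$\phi=\sum_{\psi\in\Psi}\psi^{-1},\qquad w=\sum_{z\in Z}\phi(z)\tau(z)v_o-\sum_{z\in Z}\phi(z)\tau(\mu^2z)v_y .$$
The first sum is nonzero and involves only characters in $\Psi$. The second involves only characters in the translate of $\Psi$ by $\mu^{-2}$, which is disjoint from $\Psi$. Thus $w\ne0$.

The vector $s^jw$ is fixed by $\tau(\varpi^{2ej}O_{\mathfrak q})$ and has average zero under $\tau(\varpi^{2ej-1}O_{\mathfrak q})$. Hence $sw,\dots,s^Jw$ are linearly independent: in a relation with least index $j$, averaging over $\tau(\varpi^{2ej}O_{\mathfrak q})$ leaves only that term.

The function $\phi$ is invariant under $z\mapsto\lambda^2z$. Multiply (3) for $xc$ by $\phi(z)$, and sum over representatives of the orbits of this map. The result prescribes the values $(s^jw)(c)$ for $1\le j\le J$. The image of $C_0$ under these $J$ homomorphisms spans $\overline{\mathbb F}_l^{\,J}$, so it has at least $l^J$ elements. The probability is at most $l^{-J}$. ∎

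## 4. Random elements of $\Gamma$

Let $S_1\subset S$ be the set of places where $D$ splits. Then $\Gamma$ is a cocompact lattice in $G_S=\prod_{v\in S}G(k_v)$. Normalize Haar measure so that its covolume is $1$. Fix a standard maximal compact subgroup $K_S=\prod K_v$, and normalize absolute values as in the product formula.

For $v\in S_1$ and $g\in K_v\operatorname{diag}(y,y^{-1})K_v$ with $|y|_v\ge1$, put $\|g\|_v=|y|_v$. For a large real number $n$, set
$$X=\exp(n|S_1|),\qquad \Lambda=\log n .$$
The ball $\{g:\|g_v\|_v\le \exp(n)\text{ for all }v\in S_1\}$ has volume $\asymp X^2$. Let $\beta_n$ be its uniform probability density. Fix a continuous, symmetric, compactly supported probability density $\alpha$ on $G_S$. Define a measure on $\Gamma$ by
$$\nu_n(\gamma)=(\alpha*\beta_n*\alpha)(\gamma)\ll X^{-2}.$$

**Lemma 4.** *Let $\Delta$ be a normal subgroup of finite index in $\Gamma$, and let $d\ge1$ bound the diameter of $\Gamma/\Delta$. There is a constant $\epsilon>0$, independent of $\Delta$, such that*
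$$\nu_n(\gamma_0\Delta)=[\Gamma:\Delta]^{-1}+O\big(n\exp(-\epsilon n/d^2)\big).$$
*If $\Delta$ is a principal congruence subgroup, the error is $O(\exp(-n/3))$. Both estimates are uniform in $\Delta$ and $\gamma_0$.*

*Proof.* The functions $f_{\gamma}(g)=\sum_{\delta\in\Delta}\alpha(\gamma^{-1}\delta g)$ on $\Delta\backslash G_S$ have integral $1$ and uniformly bounded $L^2$-norm. Unfolding gives $\nu_n(\gamma_0\Delta)=\langle f_1,\beta_nf_{\gamma_0}\rangle$. So we must bound the norm of $\beta_n$ on functions of mean zero.

The $K_S$-invariant functions have an orthonormal basis of spherical eigenfunctions, with parameters $s_v\in i\mathbb R\cup(0,1]$ for $v\in S_1$. Here $s_v=1$ corresponds to the trivial representation. The spherical function with parameter $s$ is $O((1+\log\|g\|)\|g\|^{\operatorname{Re}s-1})$. Hence the eigenvalue of $\beta_n$ is
$$O\big(n\exp(-n\max_v(1-\operatorname{Re}s_v))\big).$$
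In the congruence case, Jacquet–Langlands [JL] and Gelbart–Jacquet [GJ] give $\operatorname{Re}s_v\le1/2$ for nonconstant eigenfunctions.

In general, we compare with the Cayley graph, as in work of Brooks and Burger. Let $\mathcal F$ be a bounded fundamental domain for $\Gamma$. For a unit vector $\xi$ of mean zero and $\sigma\in\Gamma/\Delta$, put
$$\mathcal E(\sigma)^2=\sum_{\gamma\in\Gamma/\Delta}\iint_{\mathcal F\times\mathcal F}|\xi(\gamma f)-\xi(\gamma\sigma f')|^2\,df\,df'.$$
Then $\mathcal E$ is subadditive and the mean of $\mathcal E^2$ is $2$. So $\mathcal E(\sigma)\ge1/d$ for some generator $\sigma$, where we count $1$ as a generator.

Fix a symmetric, $K_S$-bi-invariant, compactly supported probability density $\beta$ which is bounded below on $\mathcal F^{-1}\sigma\mathcal F$ for all generators $\sigma$. Then $\langle\xi-\beta\xi,\xi\rangle\gg d^{-2}$. The eigenvalue of $\beta$ is Lipschitz in the real parameters $s_v\in[0,1]$, and equals $1$ when all $s_v=1$. Therefore $\max_v(1-\operatorname{Re}s_v)\gg d^{-2}$. ∎

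In particular $\nu_n(\Gamma)\to1$. For a condition $\mathcal C$ depending only on $\gamma$ modulo an ideal $\mathfrak n$,
$$\nu_n(\mathcal C)=\mathbb P(\mathcal C)+O\big(N\mathfrak n^4\exp(-n/3)\big),\tag{5}$$
where $\mathbb P$ is Haar probability measure on $\prod K_{\mathfrak r}$. Under $\mathbb P$, conditions at different primes are independent.

Write $t$ for the reduced trace of $\gamma$. The trace map on $\mathrm{SL}_2$ is smooth away from the scalars. For odd $\mathfrak r\notin\mathcal A$, it follows that
$$\mathbb P\big(v_{\mathfrak r}(t-2)=1\big)=N\mathfrak r^{-1}+O(N\mathfrak r^{-2}),\qquad \mathbb P(\mathfrak r^2\mid t^2-4)=O(N\mathfrak r^{-2}).\tag{6}$$

A *box of size $R$* is a set $\{x:|x|_v\le R_v\text{ for }v\in S\}$ with $\prod R_v=R$. Subdividing the box and using the product formula gives:
$$\text{a residue class modulo $\mathfrak n$ has $O(1+R/N\mathfrak n)$ elements in a box of size $R$.}\tag{7}$$
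The traces of elements in the support of $\nu_n$ lie in a box of size $O(X)$, with $R_v\asymp\exp(n)$ for $v\in S_1$. From now on, $t$ ranges over this box.

"Almost all $\gamma$" means all outside a set of $\nu_n$-measure $o(1)$ as $n\to\infty$. Call a set of traces *negligible* if it has $O(X\exp(-\epsilon\Lambda^4))$ elements for some fixed $\epsilon>0$.

**Lemma 5.** *(a) Let $f$ be a nonzero regular function on $G$ with $f(\Gamma)\subset O$. For almost all $\gamma$, either $f(\gamma)=0$ or $f(\gamma)$ has at most $\Lambda^2$ distinct prime factors.*

*(b) For almost all $\gamma$, the trace avoids any given negligible set.*

*Proof.* (a) A nonzero value $f(\gamma)$ has norm $\exp(O(n))$, so it has $O(1)$ prime factors of norm above $\exp(n/20)$. We have $\mathbb P(\mathfrak r\mid f)=O(1/N\mathfrak r)$. By (5), the mean number of smaller prime factors is $O(\Lambda)$. Apply Markov's inequality.

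(b) Write $D=E_0\oplus E_0\mathbf j$, where $E_0$ is a quadratic field, $\mathbf j$ induces its nontrivial automorphism, and $\mathbf j^2\in k^\times$. For $\gamma=z+w\mathbf j$ we have
$$\operatorname{Tr}z=t,\qquad \operatorname{Nm}z-\mathbf j^2\operatorname{Nm}w=1 .$$
Fix a nonzero $b\in O$ such that $bz$ and $bw$ are always integral over $O$. By (7), each $t$ allows $O(X)$ values of $z$. Each $z$ determines $f(\gamma)=\operatorname{Nm}(bw)$.

If $f(\gamma)=0$, then $w=0$. Otherwise, by (a), we may assume $f(\gamma)$ has at most $\Lambda^2$ prime factors. Each has exponent $O(n)$, so there are $\exp(O(\Lambda^3))$ choices for the ideal $(bw)$. By Dirichlet's unit theorem, each ideal has $n^{O(1)}$ generators of the permitted size. Thus each trace carries mass $O(X^{-1}\exp(O(\Lambda^3)))$, after discarding the exceptional set in (a). ∎

## 5. A sieve for square classes

For $a\in k^\times/k^{\times2}$, let $\mathfrak d(a)$ be the product of the primes at which $a$ has odd valuation, and put $\operatorname{ht}(a)=N\mathfrak d(a)$. Each ideal $\mathfrak d$ arises from $O(1)$ classes. For odd $\mathfrak r$, put $\chi_{\mathfrak r}(a)=0$ if $\mathfrak r\mid\mathfrak d(a)$. Otherwise put $\chi_{\mathfrak r}(a)=1$ or $-1$ according as $a$ is or is not a square in $k_{\mathfrak r}$.

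Let $P$ be any set of $m=\lfloor\Lambda^6\rfloor$ primes with norms in $[\Lambda^{12},2\Lambda^{12})$. Put
$$P(t)=\{\mathfrak q\in P:\ 2+t\text{ and }2-t\text{ are nonzero squares modulo }\mathfrak q\}.$$
Counting points on $x^2+y^2=4$ shows that $\mathfrak q\in P(t)$ holds for $N\mathfrak q/4+O(1)$ residues $t$ modulo $\mathfrak q$.

Call a class $a$ **admissible for $t$** if:

- (A1) $\mathfrak d(a)$ divides $t^2-4$;
- (A2) $\chi_{\mathfrak r}(a)\ne-1$ for every odd $\mathfrak r$ with $v_{\mathfrak r}(t-2)=1$;
- (A3) $\chi_{\mathfrak q}(a)=1$ for every $\mathfrak q\in P(t)$.

**Proposition 6.** *For almost all $\gamma$, uniformly in $P$, we have $t\neq\pm2$, and no nontrivial coset of $\langle2+t,2-t\rangle$ in $k^\times/k^{\times2}$ consists of admissible classes.*

*Proof.* By Lemma 5, we may assume that $t^2-4$ is nonzero and has at most $\Lambda^2$ prime factors. Since $\sum_{P}1/N\mathfrak q\to0$, (5) also lets us assume it is prime to $P$. We therefore need only consider classes $a$ for which $\mathfrak d(a)$ is prime to $P$ and has at most $\Lambda^2$ prime factors. For such $a$, condition (A1) confines $t$ to at most $2^{\Lambda^2}$ residues modulo $\mathfrak d(a)$.

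Let $P'\subset P$ and $R\ge\prod_{P'}N\mathfrak q$. For any signs $\epsilon_{\mathfrak q}=\pm1$,
$$\#\{a:\operatorname{ht}(a)\le R,\ \chi_{\mathfrak q}(a)=\epsilon_{\mathfrak q}\text{ for all }\mathfrak q\in P'\}\ll2^{-|P'|}R.\tag{8}$$
Indeed, $a$ has a representative generating $\mathfrak d(a)\mathfrak c^2$, with $\mathfrak c$ in a fixed finite set of integral ideals. Multiplying by the square of a unit moves it into a fixed box of size $O(R)$. Now apply (7).

Put $Y=\exp(\Lambda^5)$. Suppose a coset as in the statement exists, and let $a$ have least height in it. Note that $a\neq1$.

**Case 1: $\operatorname{ht}(a)\le Y$.** Fix $a$. Let $\mathcal R$ be the set of odd primes $\mathfrak r\notin\mathcal A$ with $N\mathfrak r\le\exp(\sqrt n)$ and $\chi_{\mathfrak r}(a)=-1$. Let $\chi$ be the quadratic Hecke character of $k(\sqrt a)/k$, and put $\sigma=1+n^{-1/2}$. The conductor of $\chi$ has norm $O(Y)$, so the standard upper bound gives $L(\sigma,\chi)\ll(\log Y)^{O(1)}$. Hence
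$$\sum_{\mathfrak r\text{ odd}}\frac{1-\chi_{\mathfrak r}(a)}{N\mathfrak r^{\sigma}}=\log\frac{\zeta_k(\sigma)}{L(\sigma,\chi)}+O(1)\ge\tfrac12\log n-O(\log\Lambda).$$
Primes of norm above $\exp(\sqrt n)$ contribute $O(1)$, and divisors of $\mathfrak d(a)$ contribute $O(\log\Lambda)$. Therefore
$$\sum_{\mathfrak r\in\mathcal R}1/N\mathfrak r\ge\tfrac14\log n-O(\log\Lambda).$$

By (A2), none of the events $v_{\mathfrak r}(t-2)=1$ with $\mathfrak r\in\mathcal R$ occurs. Let $p_{\mathfrak r}$ be their probabilities, given by (6). Truncate inclusion–exclusion at the even depth $b=2\lfloor n^{1/4}\rfloor$. The number of terms and the norms of the moduli are $\exp(O(n^{3/4}))$. By (5), the mass of those $\gamma$ satisfying (A1) and (A2) is at most
$$\mathbb P\big(\mathfrak d(a)\mid t^2-4\big)\left(\prod_{\mathcal R}(1-p_{\mathfrak r})+\frac{(\sum_{\mathcal R}p_{\mathfrak r})^{b+1}}{(b+1)!}\right)+O(\exp(-n/4)).$$
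Since $\sum p_{\mathfrak r}=O(\Lambda)$, the bracket is $O(n^{-1/4}\Lambda^{O(1)})$. The sum of the first factor over $a$ is
$$\ll\prod_{N\mathfrak r\le Y}\big(1+O(1/N\mathfrak r)\big)=\Lambda^{O(1)}.$$
There are $O(Y)$ classes $a$, so Case 1 has total mass $o(1)$.

**Case 2: $Y<\operatorname{ht}(a)\le X/Y$.** Fix $P'\subset P$ with $\lfloor\Lambda^4\rfloor$ elements, so that $\prod_{P'}N\mathfrak q\le Y$. Suppose $\chi_{\mathfrak q}(a)=-1$ at exactly $j$ primes of $P'$. At each of them, (A3) confines $t$ to at most $4/5$ of the residues. The ideal $\mathfrak d(a)\prod_{P'}\mathfrak q$ has norm at most $X$. By (7), $a$ is admissible for
$$O\big(2^{\Lambda^2}(4/5)^jX/\operatorname{ht}(a)\big)$$
traces. Use (8) to sum over sign patterns and over the $O(n)$ dyadic ranges of heights. The total is $O(n2^{\Lambda^2}(9/10)^{|P'|}X)$, which is negligible.

**Case 3: $\operatorname{ht}(a)>X/Y$.** For each $a'$ in the coset, (A1) shows that $\mathfrak d(a')\,\mathfrak d(a'(4-t^2))$ divides $t^2-4$. The latter has norm $O(X^2)$. So every class in the coset has height between $X/Y$ and $O(XY)$.

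By (7), the Chinese remainder theorem and Hoeffding's inequality, the traces with $|P(t)|<m/5$ form a negligible set. For the other traces, (A3) gives
$$\sum_{\mathfrak q\in P}\chi_{\mathfrak q}(a)\big(1+\chi_{\mathfrak q}(2+t)\big)\big(1+\chi_{\mathfrak q}(2-t)\big)=4|P(t)|\ge\frac{4m}{5}.$$
Hence some $a'$ in the coset has $\sum_P\chi_{\mathfrak q}(a')\ge m/5$. By (8) and Hoeffding's inequality, there are $O(XY\exp(-m/50))$ such classes of height $O(XY)$. Each class of height above $X/Y$ satisfies (A1) for $O(2^{\Lambda^2}Y)$ traces. The total is $O(X\exp(3\Lambda^5-m/50))$, which is negligible.

Lemma 5(b) disposes of Cases 2 and 3. ∎

## 6. Proof of Theorem A

Suppose $C_0\ne1$. Choose $M$ and $V$ as in §3, and put $\eta=[\hat\Gamma:V]^{-1}$. By Lemma 4, $\nu_n(\Gamma\cap V)\to\eta$.

**Choice of $\Omega$.** We claim there are a finite set of primes $\Sigma$ and an integer $B$ such that, for large $n$, the conditions
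$$v_{\mathfrak r}(t^2-4)\le1\quad(\mathfrak r\notin\Sigma),\qquad v_{\mathfrak r}(t^2-4)\le B\quad(\mathfrak r\in\Sigma)\tag{9}$$
hold outside a set of mass at most $\eta/2$.

By (7), the traces for which $t+2$ or $t-2$ is divisible by the square of a prime of norm above $\exp(\sqrt n)$ number $O(X\exp(-\sqrt n))$. They are negligible. By (5) and (6), smaller primes outside $\Sigma$ contribute mass $O(\sum_{\mathfrak r\notin\Sigma}N\mathfrak r^{-2})+o(1)$. So we take $\Sigma$ large, containing $\mathcal A$ and the even primes. We then take $B$ large, using $\mathbb P(t_{\mathfrak r}^2=4)=0$. This proves the claim.

Define $\Omega$ by taking $\Omega_{\mathfrak r}=G(k_{\mathfrak r})\cap\mathfrak r^{-B}\mathcal O_{\mathfrak r}$ for $\mathfrak r\in\Sigma$.

**Choice of $n$, $P$ and $\gamma$.** By Lemma 2, there are arbitrarily large $Q$ for which $W(M)\cap\mathrm{Spl}(k(\sqrt{-1}))$ has at least $Q^{1/2}$ primes with norms in $[Q,2Q)$. Define $n$ by $\Lambda^{12}=Q$, and choose $P$ among these primes.

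For $\mathfrak q\in P$, the bound in Proposition 3(b) is $\exp(O((\log\log n)^2))=n^{o(1)}$. Summing Lemma 4 over the cosets in Proposition 3(a), we find that the $\mathfrak q$-exceptional elements of $\Gamma$ have mass $O(Q^{-2})$. Summed over $P$, this is $o(1)$.

The traces with $|t|_v$ bounded at some $v\in S_1$ are negligible, and $x^2-tx+1$ splits over $k_v$ when $|t|_v$ is large. So for large $Q$ there is $\gamma\in\Gamma\cap V$ such that:

- (9) holds;
- $\gamma$ is not $\mathfrak q$-exceptional for any $\mathfrak q\in P$;
- the conclusion of Proposition 6 holds;
- every place of $S_1$ splits in the quadratic field $E=k(\gamma)\subset D$.

**The units of $E$.** Let $U$ be the group of $S$-units of $E$ with norm $1$ to $k$. By Dirichlet's theorem it has rank $|S_1|\ge2$. It also contains $-1$, so
$$|U/U^2|\ge8.\tag{10}$$
This is where higher rank is used.

We have $U\subset\Omega$. Indeed, by (9), the order $O_{\mathfrak r}[\gamma]$ is maximal for $\mathfrak r\notin\Sigma$. For $\mathfrak r\in\Sigma$, the maximal order lies in $(t^2-4)^{-1}O_{\mathfrak r}[\gamma]$.

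Write $u\in U$ as $y/\bar y$ by Hilbert 90, and define
$$\kappa(u)=y\bar y=y^2/u\ \in k^\times/k^{\times2}.$$
This is a homomorphism with kernel $U^2$: if $y\bar y=c^2$ with $c\in k$, then $u=(y/c)^2$ and $y/c\in U$. Taking $y=1\pm\gamma$ gives $\kappa(\pm\gamma)=2\pm t$.

Every class $\kappa(u)$ is admissible for $t$:

- A prime not dividing $t^2-4$ is unramified in $E$, so $y^2/u$ has even valuation there. This gives (A1).
- An odd prime with $v_{\mathfrak r}(t-2)=1$ ramifies in $E$, so a local norm of even valuation is a square. This gives (A2).
- Let $\mathfrak q\in P(t)$. Since $-1$ is a square modulo $\mathfrak q$, so is $t^2-4$. Thus $\gamma$ has distinct eigenvalues $\lambda^{\pm1}$ in $O/\mathfrak q$. They are squares, because $2+t=(1+\lambda)^2/\lambda$. As $\gamma$ commutes with $u\in\Omega$ and is not $\mathfrak q$-exceptional, the eigenvalues of $u_{\mathfrak q}$ are squares. Hence $y^2/u$ is a square in $k_{\mathfrak q}$. This gives (A3).

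By (10), $\kappa(U)$ contains a nontrivial coset of $\langle2+t,2-t\rangle$. This contradicts Proposition 6. So $C_0=1$, and (K1) completes the proof. ∎

## 7. Other groups

**Proposition 7.** *Let $G$ satisfy (H) and (MP), and let $\theta$ be a $k$-automorphism of order two. Suppose there is a subset $\mathcal G\subset G(k)$, dense in $\hat G$, with the following property. For each $g\in\mathcal G$, the element $g\theta(g)^{-1}$ lies in a $k$-subgroup $H\cong R_{k'/k}\mathrm{SL}_1(D')$, where $k'$ is a field and $D'$ is a quaternion algebra split at two places above $S$. Then $C$ is central and finite.*

*Proof.* The automorphism $\theta$ extends to $\hat G$. Its fixed group is reductive of positive dimension, so it contains a nontrivial $k$-torus $T$. Suppose $C_0\neq1$ and choose $M$ as in §2. By Lemma 2, some $\mathfrak q\in W(M)$ splits completely in a Galois splitting field of $T$. Taking norms from that field shows that $T(k)$ is unbounded in $G(k_{\mathfrak q})$.

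*Step 1: commuting lifts.* Let $g\in\mathcal G$ and $\gamma=g\theta(g)^{-1}\in H(k)$. Apply Theorem A (or [Se], if $D'$ is split) to the places of $k'$ above $S$, omitting the finite places where $D'$ ramifies. Omitting them does not change the commensurability class of arithmetic subgroups. We obtain a continuous map $\hat H\to\hat G$, and the congruence kernel of $\hat H$ is central. Since $[k':k]$ is bounded, its order divides an integer $b$ independent of $g$.

Fix a compact open lattice $\mathfrak u\subset\operatorname{Lie}G(k_{\mathfrak q})$ such that $\exp$ converges on $b^{-1}\mathfrak u$. Suppose $\gamma_{\mathfrak q}$ is near $1$ and $\xi\in\mathfrak u\cap k_{\mathfrak q}\log\gamma_{\mathfrak q}$. Then $\exp(\xi/b)\in H(k_{\mathfrak q})$ commutes with $\gamma_{\mathfrak q}$. The $b$-th power of a lift to $\hat H$ commutes with $\gamma$. Hence $\exp\xi$ has a lift to $\hat G$ commuting with $\gamma$.

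*Step 2: passage to the limit.* Let $c\in C_0$ and $x=c\theta(c)^{-1}$, and let $Z(x)$ be the centralizer of $x$ in $\hat G$. Take $\xi\in\mathfrak u$ with $\theta\xi=-\xi$, and let $p$ be the residue characteristic. By density, choose $g_j\in\mathcal G$ tending to $c$, with $(g_j)_{\mathfrak q}$ so close to $\exp(p^j\xi/2)$ that
$$p^{-j}\log\big(g_j\theta(g_j)^{-1}\big)_{\mathfrak q}\to\xi .$$
Step 1 and compactness give $\exp\xi\in\pi(Z(x))$.

The $(-1)$-eigenspace of $\theta$ generates the Lie algebra. So $\pi(Z(x))$ contains an open subgroup of $G(k_{\mathfrak q})$ which is independent of $c$. Conjugating $c$ by $T(k)$ shows that it contains all $T(k)$-conjugates of this subgroup. They generate an open subgroup with unbounded normalizer, which is $G(k_{\mathfrak q})$ by (K3). Thus $Z(x)C_0\supset\hat G_{\mathfrak q}$. In other words,
$$\hat G_{\mathfrak q}\text{ preserves the $C_0$-conjugacy class of }c\theta(c)^{-1}\text{ for every }c\in C_0.\tag{11}$$
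Also, by Lemma 1(a), the closed normal subgroup generated by all $g\theta(g)^{-1}$, $g\in\hat G$, contains $\hat G^+$.

*Step 3: $C_0/M$ abelian.* Let $A=C_0/[C_0,C_0]$, and let $A'$ be the subgroup fixed by $\hat G_{\mathfrak q}$. It is stable under $\hat G$ and $\theta$. By (11), $\theta$ acts trivially on $A/A'$. Then so does every $g\theta(g)^{-1}$, and hence so does $\hat G^+$. Lemma 1(b) gives $A=A'$, contradicting $\mathfrak q\in W(M)$.

*Step 4: $C_0/M$ nonabelian.* If $\theta$ fixed every conjugate of $M$, then so would every $g\theta(g)^{-1}$, and hence $\hat G^+$. So, replacing $M$ by a conjugate, we may assume $\theta M\ne M$.

Choose $c\in C_0\setminus M$ lying in every other open normal subgroup with nonabelian simple quotient. Among these subgroups and $M$, exactly $M$ and $\theta M$ fail to contain $c\theta(c)^{-1}$. By (11), $\hat G_{\mathfrak q}/C_0$ permutes this pair. It has no open subgroup of index two, so it fixes $M$. This is again a contradiction. ∎

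### Proof of Theorem B

We use the Howe–Moore mixing theorem [HM] in the following form. If the powers of $a\in G_S$ tend to infinity and $\mathcal U,\mathcal U'\subset G_S$ are nonempty open sets, then any coset of an $S$-arithmetic subgroup meets $\mathcal Ua^j\mathcal U'$ for all large $j$. Such cosets form a basis for the topology of $G(k)$ induced from $\hat G$. Below, $\gamma=g\theta(g)^{-1}$.

**Case (1).** Choose a quadratic field $k(\sigma)$, with $\sigma^2\in k$, which is nonsplit at the non-complex places of $S$ and at the ramified places of $D$. It halves the index of $D$, so it embeds in $D$. Let $\theta$ be conjugation by $\sigma$.

For $v\in S$, the $k(\sigma)\otimes_k\Delta_v$-module $\Delta_v^{r_v}$ has a free summand of rank $\lfloor r_v/2\rfloor$. So in a suitable basis, $\sigma$ has that many diagonal blocks $\left(\begin{smallmatrix}0&\sigma^2\\1&0\end{smallmatrix}\right)$. Let $a_v$ act on these blocks by $\operatorname{diag}(y_i,y_i^{-1})$, where the $y_i\in k_v$ have distinct absolute values greater than $1$. Let it act trivially on any remaining summand. Then $\theta(a)=a^{-1}$.

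Take $\mathcal U,\mathcal U'$ to be small neighbourhoods of $1$. For $g\in\mathcal Ua^j\mathcal U'$, the element $\gamma$ is conjugate to $\omega a^j\omega'a^j$ with $\omega,\omega'$ near $1$. On every exterior power of the natural representation, its spectral radius at $v$ is at most a constant times that of $a_v^{2j}$. Taking traces gives the reverse inequality on those exterior powers where $a_v$ has a simple dominant eigenvalue. Log-concavity in the exterior degree extends it to all of them. So the absolute values of the eigenvalues of $\gamma$ agree with those of $a_v^{2j}$ up to bounded factors.

Since $\sigma$ inverts $\gamma$, the algebra $D'=k[\sigma,\gamma]$ is a quaternion algebra over the field $k'=k[\gamma+\gamma^{-1}]$, and $\gamma\in\mathrm{SL}_1(D')$. For large $j$, the conjugates of $\gamma+\gamma^{-1}$ in $\bar k_v$ have $\lfloor r_v/2\rfloor$ distinct large absolute values. These give distinct places of $k'$ which split in $k'(\gamma)$ and hence split $D'$. Proposition 7 applies.

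**Cases (2) and (3).** Let $L$ be a line over the division algebra. Let $\sigma$ act as $-1$ on $L$ and as $1$ on $L^\perp$, and let $\theta$ be the induced automorphism of $G$. Then $\gamma$ acts as $\sigma'\sigma$, where $\sigma'=g\sigma g^{-1}$. In particular it acts trivially on the orthogonal complement of $\Pi=L+gL$.

Let $f(g)$ be the $k$-linear trace of $\sigma'\sigma$. This regular function is nonconstant, since it equals $\operatorname{tr}(g^2)$ on a torus inverted by $\theta$. At an isotropic place $v$, choose a nontrivial $k_v$-cocharacter $\eta$. Its conjugates generate $G$, so the Laurent polynomial $y\mapsto f(\omega\eta(y)\omega')$ is nonconstant for generic $\omega,\omega'$. We can therefore choose $a,\mathcal U,\mathcal U'$ so that $|f|_v\to\infty$ uniformly on $\mathcal Ua^j\mathcal U'$ at both given places.

Thus every coset contains $g$ for which $\gamma$ generates an unbounded subgroup at both places. Then $\Pi$ is a nondegenerate plane. Any subgroup $R_{k'/k}\mathrm{SL}_1(D')$ containing $\gamma$ is noncompact at both places, so $D'$ splits at two places above $S$. It remains to find such a subgroup with $k'$ a field.

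In case (2), take $H=\mathrm{Spin}(\Pi)$. It has type $D_2$, and it has the required form when the discriminant of $\Pi$ is not a square. We arrange this by first shrinking the coset. Choose a large prime $\mathfrak r$ of good reduction for which the coset surjects onto $G(O/\mathfrak r)$. Modulo $\mathfrak r$, the form $h$ corresponds to a quadratic space of dimension eight, and $L$ to a nondegenerate plane. Choose a nondegenerate four-dimensional subspace $\Pi_0\supset L$ of non-square discriminant, and $\bar g\in\mathrm{Spin}(\Pi_0)$ with $L+\bar gL=\Pi_0$. Then require $g\equiv\bar g$.

In case (3), restrict all operators to $\Pi$. Let $E$ be the centre of the division algebra, and put $c=\gamma+\gamma^{-1}$. The algebra $E[c]$ commutes with $\sigma$ and $\sigma'$. It acts faithfully on $L$, because $\Pi=L+\sigma'L$, so it is a field. The elements $\sigma$ and $\gamma-\gamma^{-1}$ anticommute, and their squares $1$ and $c^2-4$ are nonzero. They generate a quaternion algebra over $E[c]$, on which the adjoint involution is of the second kind. Its special unitary group is a form of $\mathrm{SL}_2$ over $k'=k[c]$ and contains $\gamma$.

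Proposition 7 applies in both cases. ∎

### Proof of Corollary C

Kammeyer [Ka, Theorems 3 and 5 and §3] constructs two groups of type ${}^2D_4$ over a real quadratic field. They are isomorphic at all places, equal $\mathrm{Spin}(7,1)$ at both real places, and have global ranks $1$ and $0$. His argument needs only the finiteness of their congruence kernels. For the isotropic group this is [Rag]. The anisotropic group is the spin group of a quaternionic skew-hermitian form in four variables, so Theorem B(2) applies. ∎
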